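\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3.2cm,vmargin=3.6cm]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cur}[1]{[\![#1]\!]}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lip}{Lip}

\title[Duality of lightlike segments and singular fluxes]{Duality of lightlike segments and singular fluxes\\ for the Born--Infeld equation}
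\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1982, Bartnik and Simon solved the prescribed mean curvature equation in the Lorentz-Minkowski space, which is also the electrostatic Born--Infeld equation, for bounded sources. For unbounded sources the associated functional still has a unique minimizer, and the basic question has been whether this minimizer satisfies the equation. We extend the duality between minimal and maximal graphs to all dimensions and to sources given by arbitrary Radon measures, and prove that the singular part of the dual object is a superposition of lightlike segments which can stop only at charges. It follows that the equation is solvable for every integrable source, and in the plane for every measure. We also obtain the sharp bound for the dimension of the set of lightlike segments. Finally, we show that in dimension at least three the equation has no solution vanishing at infinity for two opposite point charges which are too close to each other.
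\end{abstract}

\maketitle

%==========================================================
\section{Introduction}\label{sec:1}

Let $\psi$ be a \emph{weakly spacelike} function on an open set $\Omega\subset\R^n$, $n\geq2$, that is, a locally Lipschitz function with $|\nabla\psi|\leq1$ almost everywhere, and let $\rho=\rho^+-\rho^-$ be a signed Radon measure on $\Omega$. The equation
\begin{equation}\label{eq:BI}
-\dv(W\nabla\psi)=\rho,\qquad W=W_\psi=\frac{1}{\sqrt{1-|\nabla\psi|^2}},
\end{equation}
prescribes the mean curvature of ${\rm graph}(\psi)$ in the Lorentz-Minkowski space $\mathbb{L}^{n+1}$. It also determines the potential of the charge $\rho$ in the electrostatics of Born and Infeld \cite{BoIn}. We call $\psi$ a \emph{weak solution} if $W\in L^1_{\rm loc}(\Omega)$ and \eqref{eq:BI} holds in the sense of distributions. Put $F(p)=1-\sqrt{1-|p|^2}$ for $|p|\leq1$, and $F(p)=+\infty$ for $|p|>1$. We call $\psi$ a \emph{variational solution} if
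\begin{equation}\label{eq:var}
\int_\Omega\bigl(F(\nabla\psi+\nabla\zeta)-F(\nabla\psi)\bigr)dx\geq\int_\Omega\zeta\,d\rho
\end{equation}
for all $\zeta$ in the space $\Lip_c(\Omega)$ of compactly supported Lipschitz functions.

Variational solutions are easily obtained by minimization. However, $F$ is singular at $|p|=1$, and the usual derivation of \eqref{eq:BI} from \eqref{eq:var} breaks down. The most visible obstruction is a \emph{lightlike segment}, that is, an oriented closed segment $[x,y]\subset\Omega$ with $\psi(y)-\psi(x)=|y-x|>0$. If $\psi$ is affine with slope one on a whole connected component of the intersection of $\Omega$ with a straight line, we call this component a \emph{complete lightlike line}.

When $n=2$ and $\rho=0$, we can write locally $W\nabla\psi=(-\varphi_y,\varphi_x)$, where $\varphi$ is the dual solution of the minimal surface equation. Akamine and Fujino \cite{AF} proved that $\psi$ tamely degenerates to a lightlike segment on the boundary exactly when $\varphi$ becomes infinite there. Our main theorem is an interior counterpart of this correspondence, valid in every dimension and for every measure $\rho$.

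\begin{theorem}\label{thm:1}
Let $\psi$ be a weakly spacelike function on $\Omega$ without complete lightlike lines, and $\rho$ a signed Radon measure on $\Omega$. Then the following two conditions are equivalent.
\begin{itemize}
\item[(i)] $\psi$ is a variational solution.
\item[(ii)] $\psi$ has a dual field $D=W\nabla\psi\,dx+D^s$ with $-\dv D=\rho$.
\end{itemize}
If they hold, the singular part $D^s$ has the following structure.
\begin{itemize}
\item[(iii)] For each ball $B_0\Subset\Omega$, there is a finite positive measure $\pi$ on the set of lightlike segments such that, in $B_0$,
\[
D^s=\int\cur{x,y}\,d\pi(x,y),\qquad \pi_-\leq\rho^-,\qquad \pi_+\leq\rho^+,
\]
where $\pi_-$ and $\pi_+$ are the distributions of the initial point $x$ and of the terminal point $y$. In particular,
\begin{equation}\label{eq:reduced}
-\dv(W\nabla\psi)=(\rho^+-\pi_+)-(\rho^--\pi_-)\quad\text{in }B_0.
\end{equation}
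\end{itemize}
\end{theorem}

\noindent
Here $\cur{x,y}$ is the vector measure carrying unit flux along $[x,y]$. A dual field is a vector measure whose singular part points in a direction in which $\psi$ has slope one, see Definition \ref{def:dual}. This singular part plays the role of the vertical part of a minimal graph. The assumption on complete lightlike lines is harmless, since they form a closed set which can be removed from $\Omega$ (Lemma \ref{lem:K}).

By \eqref{eq:reduced}, the equation can fail in only one way: a part of the charge is carried off along lightlike segments. The next theorem shows that there are few such segments. Let $L(\psi)$ be the union of all lightlike segments, endpoints included, which do not lie on complete lightlike lines, and let $\Hm^s$ denote the $s$-dimensional Hausdorff measure.

\begin{theorem}\label{thm:2}
Let $\psi$ be a variational solution on $\Omega\subset\R^n$.
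\begin{itemize}
\item[(a)] For every $\rho$, we have $\Hm^{n-1}(L(\psi))=0$.
\item[(b)] If $\rho\in L^q_{\rm loc}(\Omega)$ with $1<q\leq n-1$, then $\Hm^{n-q}(L(\psi))=0$.
\end{itemize}
In particular, if $n=2$ or if $\rho\in L^{n-1}_{\rm loc}(\Omega)$, then every lightlike segment extends to a complete lightlike line.
\end{theorem}

We apply these theorems to the two standard boundary value problems.
\begin{itemize}
\item[(D)] $\Omega$ is bounded, $\rho$ is finite, and we require $\psi\in C(\overline\Omega)$ and $\psi=\psi_0$ on $\partial\Omega$. Here $\psi_0\in C(\overline\Omega)$ is weakly spacelike, and $|\psi_0(x)-\psi_0(y)|<|x-y|$ whenever distinct points $x,y\in\partial\Omega$ span an open segment in $\Omega$.
\item[(E)] $\Omega=\R^n$ with $n\geq3$, $\rho$ is a finite measure or belongs to $L^p(\R^n)$ with $1\leq p\leq 2n/(n+2)$, and we require $\psi\to0$ at infinity.
\end{itemize}

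\begin{corollary}\label{cor:3}
Assume that $n=2$, or that $|\rho|$ vanishes on all $\Hm^{n-1}$-null Borel sets. Then every variational solution without complete lightlike lines is a weak solution, and each of the problems {\rm (D)} and {\rm (E)} has a unique weak solution. For {\rm (E)}, it is enough that one of $\rho^+$ and $\rho^-$ vanishes on all $\Hm^{n-1}$-null Borel sets.
\end{corollary}

\noindent
This covers all integrable sources, all integrable surface charges and, in (E), all finite positive measures. The dimensions in Theorem \ref{thm:2} and Corollary \ref{cor:3} cannot be lowered, see Section \ref{sec:ex}. The defect in \eqref{eq:reduced} is already present in the simplest configuration with charges of both signs.

\begin{theorem}\label{thm:4}
For each $n\geq3$ there is a constant $\kappa_n\in(0,\infty)$ with the following property. Let $\rho=a(\delta_p-\delta_{p'})$ with $a>0$ and $p\neq p'$, put $a_*=\kappa_n|p-p'|^{n-1}$, and let $\psi$ be the variational solution of {\rm (E)}.
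\begin{itemize}
\item[(a)] If $a<a_*$, then $\psi$ is a weak solution. It is smooth and satisfies $|\nabla\psi|<1$ in $\R^n\setminus\{p,p'\}$.
\item[(b)] If $a\geq a_*$, then $\psi$ does not depend on $a$, the segment $[p',p]$ is lightlike, and $-\dv(W\nabla\psi)=a_*(\delta_p-\delta_{p'})$.
\end{itemize}
Consequently, {\rm (E)} has a weak solution if and only if $a\leq\kappa_n|p-p'|^{n-1}$.
\end{theorem}

For bounded $\rho$, Bartnik and Simon \cite{BS} proved that lightlike segments extend to the boundary, and that variational solutions are regular elsewhere. Whether the minimizer solves \eqref{eq:BI} for unbounded sources is the main problem raised by Bonheure, d'Avenia and Pomponio \cite{BDP}, who settled the radial and the locally bounded cases. Sources in $L^q$ with $q>n$ were treated by Bonheure and Iacopetti \cite{BI1}, \cite{BI2} and by Haarala \cite{H}.

The work closest to ours is that of Byeon, Ikoma, Malchiodi and Mari \cite{BIMM}, which is based on second derivative estimates. For sources which are square integrable off a small closed set, they obtained the equation when $n=2$, and obtained it away from the closure of the lightlike segments when $n\geq3$. Maniscalco and Mari \cite{MM} carried the two-dimensional theory further, in general spacetimes. The paper \cite{BIMM} also contains examples with lightlike segments and $\rho\in L^q$ for $q<n-1$, and shows that adding two point charges to such a source destroys solvability. Its authors conjectured that lightlike segments do not occur in (D) when $q>n-1$, and asked about the case $q=n-1$ and about the dimension of the set of lightlike segments. Theorem \ref{thm:2} proves the conjecture and answers these questions.

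Sources consisting only of point charges were studied by Klyachin and Miklyukov \cite{KM} and by Kiessling \cite{K}. It was asserted in \cite{K} that in $\R^3$ the minimizer is always a classical solution off the charges, and a gap in the proof was pointed out in \cite{BDP}. The assertion is known when the charges have the same sign, are small, or are far apart, see \cite{BDP}, \cite{BCF} and also \cite{CWZ}. Theorem \ref{thm:4} shows that it is false in general.

Finally, we comment on the method. The duality between minimal and maximal graphs goes back to Calabi \cite{C} and to Jenkins and Serrin \cite{JS}, and was extended to smooth prescribed mean curvature by Lee and Manzano \cite{LM}. The equivalence of (i) and (ii) is an instance of convex duality, similar to the one for the Monge--Kantorovich problem in \cite{BB}. The essential point is (iii). Using a theorem of Smirnov \cite{S}, we decompose $D$ into curves. In optimal transport all such curves are straight. Here they bend, and a priori a curve could enter and leave the singular set along a Cantor set of times. We exclude this by a maximal inequality for weakly spacelike functions (Lemma \ref{lem:max}), which involves neither $\rho$ nor second derivatives of $\psi$.

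%==========================================================
\section{Preliminaries}\label{sec:2}

We write $B_r(x)$ for open balls, $B_r=B_r(0)$, and $|A|$ for the Lebesgue measure of $A$. The convolution of $f$ with a fixed standard mollifier is denoted by $f_\eps$. A weakly spacelike function is $1$-Lipschitz on every convex subset of $\Omega$. By mollification, the equation for a weak solution can be tested with any $\zeta\in\Lip_c(\Omega)$. Since $F$ is convex and $\nabla F(\nabla\psi)=W\nabla\psi$, every weak solution is a variational solution.

\subsection{Variational solutions}

We begin with the usual comparison principle.

\begin{lemma}\label{lem:comp}
Let $\psi_1,\psi_2$ be variational solutions on $\Omega$ for the same $\rho$. If $\{\psi_1>\psi_2\}$ is relatively compact in $\Omega$, then it is empty.
\end{lemma}

\begin{proof}
Put $\zeta=(\psi_1-\psi_2)_+\in\Lip_c(\Omega)$. We apply \eqref{eq:var} to $\psi_1$ with $-\zeta/2$ and to $\psi_2$ with $\zeta/2$. The sum of the two inequalities is
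\[
\int_{\{\zeta>0\}}\Bigl(2F\Bigl(\frac{\nabla\psi_1+\nabla\psi_2}{2}\Bigr)-F(\nabla\psi_1)-F(\nabla\psi_2)\Bigr)dx\geq0.
\]
By strict convexity $\nabla\zeta=0$, and hence $\zeta=0$.
\end{proof}

In the problem (D), the functional $\int F(\nabla\psi)\,dx-\int\psi\,d\rho$ has a minimizer by the Arzel\`a--Ascoli theorem and lower semicontinuity. In the problem (E), it has a minimizer among the weakly spacelike functions in the homogeneous Sobolev space $D^{1,2}(\R^n)$, and all such functions tend to zero at infinity, see \cite[Section 2]{BDP}. Applying Lemma \ref{lem:comp} to $\psi_1$ and $\psi_2+\eps$, we see that \emph{each of {\rm (D)} and {\rm (E)} has exactly one variational solution}. It has no complete lightlike lines, by the condition on $\psi_0$ in (D) and by boundedness in (E).

The following regularity result is used only in the proof of Theorem \ref{thm:4}.

\begin{fact}[{\cite[Corollary 4.2]{BS}}]\label{fact:BS}
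A variational solution with $\rho=0$ which has no lightlike segments is smooth and satisfies $|\nabla\psi|<1$ everywhere.
\end{fact}

As barriers we use the Lorentzian catenoids. For $r>0$, put
\[
c_r(s)=\int_0^s\frac{dt}{\sqrt{1+r^2t^{2n-2}}}.
\]
The function $\omega(x)=c_r(|x-z|)+{\rm const.}$ satisfies
\begin{equation}\label{eq:cat}
W_\omega\nabla\omega=\frac{x-z}{r|x-z|^n}.
\end{equation}
Thus $\omega$ is a weak solution whose source is a multiple of $\delta_z$.

\subsection{Lightlike segments}

In the next lemma, (b) is an averaged form of the tame degeneration in \cite{AF}, and (c) is the standard estimate for the directions of transport rays (cf.~\cite{CFM}).

\begin{lemma}\label{lem:seg}
Let $\psi$ be weakly spacelike on a ball $B$, and let $[z-\tau,z+\tau]\subset B$, $|\tau|=1$, be a lightlike segment.
\begin{itemize}
\item[(a)] If $x=z+t\tau+y\in B$ with $|t|\leq1/2$ and $y\perp\tau$, then $|\psi(x)-\psi(z)-t|\leq|y|^2$.
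\item[(b)] If the cylinder
\[
Q(z,r)=\{z+t\tau+y\mid 1/4\leq t\leq1/2,\ y\perp\tau,\ |y|\leq r\}
\]
lies in $B$, then the mean value of $1/W$ on it is at most $4r$, and that of $W$ is at least $1/(4r)$.
\item[(c)] If $[z'-\tau',z'+\tau']\subset B$, $|\tau'|=1$, is also lightlike, then $|\tau-\tau'|\leq|z-z'|$.
\end{itemize}
\end{lemma}

\begin{proof}
Comparing $\psi(x)$ with the values at $z\pm\tau$, we get
\[
1-\sqrt{(1-t)^2+|y|^2}\leq\psi(x)-\psi(z)\leq-1+\sqrt{(1+t)^2+|y|^2},
\]
which gives (a). By (a) and integration in $t$, the mean value of $1-\tau\cdot\nabla\psi$ on $Q(z,r)$ is at most $8r^2$. Since $W^{-2}\leq2(1-\tau\cdot\nabla\psi)$, Jensen's inequality gives (b). For (c), put $d=z-z'$. Then
\begin{align*}
4&=\psi(z+\tau)-\psi(z'-\tau')+\psi(z'+\tau')-\psi(z-\tau)\\
&\leq|\tau+\tau'+d|+|\tau+\tau'-d|\leq2\sqrt{4-|\tau-\tau'|^2+|d|^2}.\qedhere
\end{align*}
\end{proof}

Each lightlike segment lies in a maximal interval in $\Omega$ on which $\psi$ is affine. This interval is either a complete lightlike line, or it has an endpoint in $\Omega$.

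\begin{lemma}\label{lem:K}
The union $K$ of all complete lightlike lines is closed in $\Omega$ and disjoint from $L(\psi)$. The restriction of $\psi$ to $\Omega\setminus K$ has no complete lightlike lines.
\end{lemma}

\begin{proof}
Let $x_j\in K$ tend to $x\in\Omega$. We may assume that the directions of the corresponding lines converge to some $\tau$. Every compact part of the component of $(x+\R\tau)\cap\Omega$ through $x$ is then a limit of lightlike segments, so $x\in K$.

By Lemma \ref{lem:seg}\,(a) and scaling, $\psi$ is differentiable at each point of a complete lightlike line, and its gradient is the direction of the line. Hence a lightlike segment which meets this line lies on it. Thus $K\cap L(\psi)=\emptyset$, and every maximal interval in $L(\psi)$ has an endpoint in $\Omega\setminus K$.
\end{proof}

\begin{lemma}\label{lem:flex}
Suppose that $\psi$ has no complete lightlike lines. Then for each compact set $A\subset\Omega$ there are $\zeta\in\Lip_c(\Omega)$ and $c_A>0$ such that $\psi+\zeta$ is weakly spacelike and $|\nabla(\psi+\zeta)|\leq1-c_A$ almost everywhere on $A$.
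\end{lemma}

\begin{proof}
Let $x_0\in\Omega$. There is an open set $U\Subset\Omega$ containing $x_0$ such that no lightlike segment through $x_0$ has both endpoints on $\partial U$. Otherwise, exhausting $\Omega$ by such sets $U$ and passing to a limit of the directions, we would find a complete lightlike line through $x_0$. Define
\[
\overline\psi(x)=\inf\bigl(\psi(z)+{\rm length}(\gamma)\bigr),\qquad
\underline\psi(x)=\sup\bigl(\psi(z)-{\rm length}(\gamma)\bigr),
\]
where $z\in\Omega\setminus U$ and $\gamma$ is a path in $\Omega$ joining $z$ to $x$. These functions are weakly spacelike, satisfy $\underline\psi\leq\psi\leq\overline\psi$, and coincide with $\psi$ outside $U$. For $x=x_0$ it is enough to consider paths in the compact set $\overline U$ with $z\in\partial U$, so both extrema are attained.

Suppose that $\underline\psi(x_0)=\overline\psi(x_0)$. Then the two extremal paths form a path through $x_0$, with endpoints on $\partial U$, along which $\psi$ increases at unit rate. Since $\psi$ is $1$-Lipschitz on small balls, this path is straight, contrary to the choice of $U$. Hence we can take $c$ with $\underline\psi(x_0)<c<\overline\psi(x_0)$. The function $\max\{\underline\psi,\min\{c,\overline\psi\}\}$ is weakly spacelike, equals $\psi$ outside $U$, and is constant in a neighborhood of $x_0$. We cover $A$ by finitely many of these neighborhoods, and let $\psi+\zeta$ be the average of the corresponding functions.
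\end{proof}

\subsection{Vector measures and curves}

For a rectifiable arc $\gamma\colon[0,\ell]\to\R^n$, always parametrized by arclength, let $\cur\gamma$ be the vector measure given by $P\mapsto\int_0^\ell P(\gamma)\cdot\gamma'\,dt$. Then $\dv\cur\gamma=\delta_{\gamma(0)}-\delta_{\gamma(\ell)}$. A vector measure $T$ is called \emph{acyclic} if $\dv(fT)=0$, for a Borel function $0\leq f\leq1$, implies $fT=0$.

\begin{fact}[{\cite[Theorem C]{S}, see also \cite{PS}}]\label{fact:S}
Let $T$ be an acyclic $\R^n$-valued finite measure with compact support, whose divergence is a finite measure. Then there is a finite positive Borel measure $\eta$ on the space of nonconstant rectifiable arcs such that
\[
T=\int\cur\gamma\,d\eta(\gamma),\qquad |T|=\int\Hm^1|_\gamma\,d\eta(\gamma).
\]
Under $\eta$, the distribution of the initial point is $(\dv T)^+$, and that of the terminal point is $(\dv T)^-$.
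\end{fact}

\noindent
The two identities imply that $\eta$-almost every $\gamma$ lies in $\supp T$ and satisfies $\gamma'=(dT/d|T|)\circ\gamma$ almost everywhere.

%==========================================================
\section{Duality of lightlike segments and singular fluxes}\label{sec:3}

\subsection{Dual fields}

\begin{definition}\label{def:dual}
Let $\psi$ be weakly spacelike on $\Omega$. Let $D$ be an $\R^n$-valued Radon measure on $\Omega$, with Lebesgue decomposition $D=D^a dx+D^s$ and direction $\xi=dD/d|D|$. We call $D$ a \emph{dual field} of $\psi$ if $|\nabla\psi|<1$ and $D^a=W\nabla\psi$ almost everywhere, and
\begin{equation}\label{eq:align}
\xi\cdot\nabla\psi_\eps\to1\quad\text{in }L^1_{\rm loc}(|D^s|)\quad\text{as }\eps\to0.
\end{equation}
\end{definition}

\noindent
Since $W=\sqrt{1+|D^a|^2}$, the existence of a dual field implies $W\in L^1_{\rm loc}(\Omega)$.

\begin{proof}[Proof of the equivalence of {\rm (i)} and {\rm (ii)} in Theorem \ref{thm:1}]
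Assume (ii). To check \eqref{eq:var}, we may suppose that $\psi+\zeta$ is weakly spacelike. Then $\xi\cdot\nabla\zeta_\eps\leq1-\xi\cdot\nabla\psi_\eps$. Letting $\eps\to0$ in $\int\zeta_\eps\,d\rho=\int\nabla\zeta_\eps\cdot dD$ and using \eqref{eq:align}, we obtain $\int\zeta\,d\rho\leq\int W\nabla\psi\cdot\nabla\zeta\,dx$. The convexity of $F$ gives \eqref{eq:var}.

Conversely, assume (i). On the vector space $X$ of compactly supported fields in $L^\infty(\Omega,\R^n)$, we consider the convex function
\[
h(P)=\inf_{\zeta\in\Lip_c(\Omega)}\Bigl\{\int\bigl(F(\nabla\psi+\nabla\zeta+P)-F(\nabla\psi)\bigr)dx-\int\zeta\,d\rho\Bigr\}.
\]
By (i), we have $h(0)=0$, and more generally $h(\nabla\zeta)=\int\zeta\,d\rho$. By Lemma \ref{lem:flex}, for each compact set $A$ the function $h$ is bounded above on
\begin{equation}\label{eq:ball}
\{P\in X\mid\supp P\subset A,\ |P|\leq c_A\}.
\end{equation}
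Hence $P\mapsto\lim_{t\searrow0}h(tP)/t$ is a finite sublinear function on $X$, and the Hahn--Banach theorem gives a linear functional $\Lambda\leq h$ on $X$. Using both $\zeta$ and $-\zeta$, we find
\begin{equation}\label{eq:Lambda}
\Lambda(\nabla\zeta)=\int\zeta\,d\rho\qquad(\zeta\in\Lip_c(\Omega)).
\end{equation}
Since $\Lambda$ is bounded on the sets \eqref{eq:ball}, its restriction to continuous fields is a Radon measure $D$. By \eqref{eq:Lambda}, it satisfies $-\dv D=\rho$.

It remains to show that $D$ is a dual field. Let $\chi\in C^\infty_c(\Omega)$ with $0\leq\chi\leq1$. Applying \eqref{eq:Lambda} to $\chi\psi$ and $\chi\psi_\eps$, we have
\[
\Lambda(\chi\nabla\psi)=\int\chi\psi\,d\rho-\int\psi\nabla\chi\cdot dD=\lim_{\eps\to0}\int\chi\nabla\psi_\eps\cdot dD.
\]
If $P$ is a continuous field with $|P|\leq1$, the convexity of $F$ gives
\[
\Lambda\bigl(\chi(P-\nabla\psi)\bigr)\leq h\bigl(\chi(P-\nabla\psi)\bigr)\leq\int\chi\bigl(F(P)-F(\nabla\psi)\bigr)dx.
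\]
Therefore
\[
\int\chi P\cdot dD-\int\chi F(P)\,dx\leq\lim_{\eps\to0}\int\chi\nabla\psi_\eps\cdot dD-\int\chi F(\nabla\psi)\,dx.
\]
By Lusin's theorem, this holds for all Borel fields with $|P|\leq1$. Take $P=\xi$ on a Lebesgue null set carrying $D^s$, and $P=D^a/\sqrt{1+|D^a|^2}$ elsewhere. The latter is the unique maximum point of $p\mapsto p\cdot D^a-F(p)$. We obtain
\[
\int\chi\bigl\{(P\cdot D^a-F(P))-(\nabla\psi\cdot D^a-F(\nabla\psi))\bigr\}dx+\lim_{\eps\to0}\int\chi(1-\xi\cdot\nabla\psi_\eps)\,d|D^s|\leq0.
\]
Both integrands are nonnegative. Hence \eqref{eq:align} holds, and $\nabla\psi=D^a/\sqrt{1+|D^a|^2}$ almost everywhere, which means that $|\nabla\psi|<1$ and $D^a=W\nabla\psi$.
\end{proof}

\subsection{A maximal inequality}

The next lemma is the key to (iii). It bounds the Lorentzian area of the part of ${\rm graph}(\psi)$ from which an almost lightlike chord issues. The chords may have arbitrary lengths and directions.

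\begin{lemma}\label{lem:max}
Let $B\Subset B'$ be balls, and let $\psi$ be weakly spacelike on $B'$ with $W\in L^1(B')$. Put
\[
G_\lambda=\bigl\{z\in B\bigm||\psi(y)-\psi(z)|\geq(1-\lambda)|y-z|\text{ for some }y\in B\setminus\{z\}\bigr\}.
\]
Then, for small $\lambda>0$, there are open sets $U_\lambda$ with $G_\lambda\subset U_\lambda\subset B'$ and
\[
\int_{U_\lambda}\frac{dx}{W}=o(\lambda)\quad\text{as }\lambda\to0.
\]
\end{lemma}

\begin{proof}
Let $\mathcal T$ be a maximal $\sqrt\lambda$-separated subset of the unit sphere. For $\tau\in\mathcal T$, put $\sigma_\tau=1-\tau\cdot\nabla\psi\geq0$. Let $U^\tau$ be the union of all open segments $(x,x+t\tau)$, $t>0$, with endpoints in $B'$ and
\[
\psi(x+t\tau)-\psi(x)>(1-4\lambda)t.
\]
Each $U^\tau$ is open. We set $U_\lambda=\bigcup_{\tau\in\mathcal T}U^\tau$.

First we show that $G_\lambda\subset U_\lambda$. Let $z\in G_\lambda$, take $y$ as in the definition, and put $\ell=|y-z|$. Suppose that $\psi(y)>\psi(z)$. Choose $\tau\in\mathcal T$ within distance $\sqrt\lambda$ of $\nu=(y-z)/\ell$, and put $y'=z+\ell\tau/2$. This point is within $\ell\sqrt\lambda/2$ of the midpoint of $[z,y]$, so it lies in $B'$ when $\lambda$ is small. We have
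\[
|y-y'|^2=\ell^2\Bigl(\frac14+\frac{|\nu-\tau|^2}{2}\Bigr)\leq\frac{\ell^2}{4}(1+\lambda)^2,
\]
and hence
\[
\psi(y')-\psi(z)\geq(1-\lambda)\ell-\frac\ell2(1+\lambda)=(1-3\lambda)\frac\ell2.
\]
Prolonging $[z,y']$ slightly beyond $z$, we see that $z\in U^\tau$. If $\psi(y)<\psi(z)$, we argue in the same way with $\nu=(z-y)/\ell$ and $y'=z-\ell\tau/2$.

Next we estimate $U^\tau$. On almost every line parallel to $\tau$, the set $U^\tau$ is a union of open intervals on each of which the mean value of $\sigma_\tau$ is less than $4\lambda$. Any compact subset of this union is covered by finitely many of the intervals in such a way that no point lies in more than two of them. By Fubini's theorem,
\begin{equation}\label{eq:1d}
\int_{U^\tau}\sigma_\tau\,dx\leq8\lambda|U^\tau|.
\end{equation}
By Chebyshev's inequality, it follows that $|U^\tau|\leq2|E^\tau|$, where $E^\tau=\{x\in B'\mid\sigma_\tau(x)\leq16\lambda\}$. Now we use the identity
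\begin{equation}\label{eq:id}
2\sigma_\tau=|\nabla\psi-\tau|^2+W^{-2}.
\end{equation}
It shows that $W\geq(32\lambda)^{-1/2}$ and $|\nabla\psi-\tau|\leq\sqrt{32\lambda}$ on $E^\tau$. By the second inequality and the separation of $\mathcal T$, a point belongs to at most $C_n$ of the sets $E^\tau$, where $C_n$ depends only on $n$. Since $W\in L^1(B')$,
\[
\sum_{\tau\in\mathcal T}|U^\tau|\leq2C_n\bigl|\{x\in B'\mid W(x)\geq(32\lambda)^{-1/2}\}\bigr|=o(\sqrt\lambda).
\]
Finally, \eqref{eq:id}, the Cauchy--Schwarz inequality and \eqref{eq:1d} give
\[
\int_{U^\tau}\frac{dx}{W}\leq\int_{U^\tau}\sqrt{2\sigma_\tau}\,dx\leq4\sqrt\lambda\,|U^\tau|.
\]
Summing over $\tau$, we obtain the assertion.
\end{proof}

\subsection{Structure of the singular part}

\begin{proof}[Proof of {\rm (iii)} in Theorem \ref{thm:1}]
Take balls $B_0\Subset B\Subset B'\Subset\Omega$ and a function $\chi\in C_c^\infty(B)$ with $0\leq\chi\leq1$ and $\chi=1$ on $B_0$. Put $T=\chi D$. Then $\dv T=-\chi\rho+\nabla\chi\cdot D$ is a finite measure, which equals $-\rho$ in $B_0$.

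Let $N$ be a Borel set of Lebesgue measure zero which carries $D^s$, and outside of which $\psi$ is differentiable with $|\nabla\psi|<1$. Define
\[
\sigma=1-|\nabla\psi|\quad\text{on }\Omega\setminus N,\qquad\sigma=0\quad\text{on }N.
\]
Thus $N=\{\sigma=0\}$, and $\sigma<1$ holds $|D|$-almost everywhere. By \eqref{eq:align} on $N$, and by dominated convergence outside $N$,
\begin{equation}\label{eq:conv}
\xi\cdot\nabla\psi_\eps\to1-\sigma\quad\text{in }L^1(|T|).
\end{equation}
If $0\leq f\leq1$ and $\dv(fT)=0$, then $0=\int f\nabla\psi_\eps\cdot dT\to\int f(1-\sigma)\,d|T|$, so that $fT=0$. Hence $T$ is acyclic, and we can take $\eta$ as in Fact \ref{fact:S}. Along a sequence $\eps\to0$, the convergence \eqref{eq:conv} holds in $L^1(\Hm^1|_\gamma)$ for $\eta$-almost every $\gamma$. Therefore $\eta$-almost every arc $\gamma\colon[0,\ell]\to B$ satisfies
\begin{equation}\label{eq:chain}
(\psi\circ\gamma)'=1-\sigma\circ\gamma\quad\text{almost everywhere}.
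\end{equation}
For such an arc, let $m(\gamma)$ be the mean value of $\sigma\circ\gamma$ on $[0,\ell]$, and put $S(\gamma)=\gamma^{-1}(N)$.

Let $U_\lambda$ be as in Lemma \ref{lem:max}. We claim that
\begin{equation}\label{eq:lower}
\int_{\gamma^{-1}(U_\lambda)}\sigma\circ\gamma\,dt\geq\frac\lambda5|S(\gamma)|\qquad\text{if }m(\gamma)>\lambda.
\end{equation}
Let $t\in S(\gamma)$ be a Lebesgue point of $\sigma\circ\gamma$. The mean value of $\sigma\circ\gamma$ on $[t-s,t+s]\cap[0,\ell]$ is continuous in $s$, tends to $0$ as $s\to0$, and equals $m(\gamma)$ for $s=\ell$. Hence $t$ lies in a closed interval $J_t$ on which the mean value is exactly $\lambda$.

Any point $t'\in J_t$ cuts $J_t$ into at most two nondegenerate intervals, and on one of them the mean value is at most $\lambda$. If $t''$ is the other endpoint of this interval, then \eqref{eq:chain} gives
\[
|\psi(\gamma(t''))-\psi(\gamma(t'))|\geq(1-\lambda)|t''-t'|\geq(1-\lambda)|\gamma(t'')-\gamma(t')|,
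\]
and in particular $\gamma(t'')\neq\gamma(t')$. Thus $\gamma(J_t)\subset G_\lambda\subset U_\lambda$. By Vitali's covering lemma, some disjoint family of the intervals $J_t$ has total length at least $|S(\gamma)|/5$. This proves \eqref{eq:lower}.

We integrate \eqref{eq:lower} with respect to $\eta$. Since $\sigma$ vanishes on $N$,
\[
\frac\lambda5\int_{\{m>\lambda\}}|S(\gamma)|\,d\eta
\leq\int_{U_\lambda}\sigma\,d|T|
\leq\int_{U_\lambda}(1-|\nabla\psi|)W\,dx
\leq\int_{U_\lambda}\frac{dx}{W}=o(\lambda).
\]
Dividing by $\lambda$ and letting $\lambda\to0$, we conclude by monotone convergence that $|S(\gamma)|=0$ for $\eta$-almost every $\gamma$ with $m(\gamma)>0$.

On the other hand, if $m(\gamma)=0$, then almost all of $\gamma$ lies in $N$. Moreover,
\[
\ell=\psi(\gamma(\ell))-\psi(\gamma(0))\leq|\gamma(\ell)-\gamma(0)|
\]
by \eqref{eq:chain}, so $\gamma$ is a lightlike segment. Let $\pi$ be the restriction of $\eta$ to $\{m=0\}$. Restricting the identity $T=\int\cur\gamma\,d\eta$ to $N$, we obtain
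\[
\chi D^s=\int\cur{x,y}\,d\pi(x,y).
\]
Since $\pi\leq\eta$, we have $\pi_-\leq(\dv T)^+$ and $\pi_+\leq(\dv T)^-$, that is, $\pi_\pm\leq\rho^\pm$ in $B_0$. Finally, $-\dv D^s=\pi_+-\pi_-$ in $B_0$, and \eqref{eq:reduced} follows.
\end{proof}

%==========================================================
\section{Size of the lightlike set and solvability}\label{sec:4}

\subsection{Proof of Theorem \ref{thm:2}}

By Lemma \ref{lem:K}, we may assume that there are no complete lightlike lines. Then $W\in L^1_{\rm loc}(\Omega)$ by Theorem \ref{thm:1}. We put $q=1$ in the case (a). Replacing $(\psi,\rho)$ by $(-\psi,-\rho)$ exchanges the two ends of each segment. It is therefore enough to treat the maximal lightlike intervals whose terminal point lies in $\Omega$.

We first divide these intervals into countably many families. Let $I$ be one of them, with direction $\tau$ and terminal point $b$. Take a rational number $l>0$ such that $I$ is longer than $3l$ and $B_{10l}(b)\Subset\Omega$. Take a unit vector $e$ with $e\cdot\tau\geq3/4$ from a fixed countable dense set. If $o\in\mathbb{Q}^n$ is close enough to $b-3l\tau/2$, then the hyperplane $o+e^\perp$ meets $I$ at a point $z\in B_l(o)$ with $l<|z-b|<2l$. We have $\psi<\psi(z)+2l$ on $\partial B_{2l}(z)$. Indeed, equality at a point $x$ would give $\psi(x)-\psi(z-l\tau)=3l$, hence $x=z+2l\tau$, and $I$ would extend beyond $b$.

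The problem is invariant under translations and dilations of $\mathbb L^{n+1}$, so we normalize $o=0$ and $l=1$. We are reduced to the following situation. We have $B_4\Subset\Omega$, a unit vector $e$ and a rational number $\delta>0$, and $Z$ is the set of points $z\in B_1\cap e^\perp$ for which there is a unit vector $\tau(z)$ such that
\begin{equation}\label{eq:family}
\begin{gathered}
e\cdot\tau(z)\geq3/4,\qquad[z-\tau(z),z+\tau(z)]\text{ is lightlike},\\
\psi\leq\psi(z)+2-\delta\quad\text{on }\partial B_2(z).
\end{gathered}
\end{equation}
We must show that the union of the lines $\Gamma_z=z+\R\tau(z)$, $z\in Z$, is $\Hm^{n-q}$-null.

Let $k(r)$ be the largest cardinality of an $r$-separated subset of $Z$. By Lemma \ref{lem:seg}\,(c), the map $\tau$ is $1$-Lipschitz. Hence a fixed bounded part of the union of the lines is covered by $O(k(r)/r)$ balls of radius $O(r)$. Thus it suffices to prove
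\begin{equation}\label{eq:goal}
k(r)\,r^{n-1-q}\to0\quad\text{as }r\to0.
\end{equation}
For $z,z'\in Z$, we have $\dist(z,\Gamma_{z'})\geq\frac34|z-z'|$ since $z-z'\perp e$. Using Lemma \ref{lem:seg}\,(c) again, we get
\begin{equation}\label{eq:sep}
\dist(z+t\tau(z),\Gamma_{z'})\geq\tfrac14|z-z'|\qquad(|t|\leq1/2).
\end{equation}
Below, $r$ is small, and all constants are positive and depend only on $n$ and $q$.

\smallskip
\noindent\emph{Proof of} (a).
Let $z_1,\dots,z_k\in Z$ be $r$-separated, where $k=k(r)$. By \eqref{eq:sep}, the cylinders $Q(z_i,r/10)$ are disjoint. If $A_r$ denotes their union, then Lemma \ref{lem:seg}\,(b) gives
\[
k(r)\,r^{n-2}\leq C\int_{A_r}W\,dx.
\]
Since $W\in L^1(B_4)$, the left-hand side is bounded. Hence $|A_r|\leq Ck(r)r^{n-1}\to0$, and so the right-hand side tends to zero. This is \eqref{eq:goal}.

\smallskip
\noindent\emph{Proof of} (b).
As in \cite{BS}, we compare $\psi$ with catenoids, but we replace the maximum principle by an energy estimate. From the definition of $c_r$, for $0<r\leq1$,
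\begin{equation}\label{eq:cr}
\begin{aligned}
&0\leq s-c_r(s)\leq C_0r^2&&(0\leq s\leq2),\\
&s-c_r(s)\geq\alpha r^2,\quad\sqrt{1-c_r'(s)^2}\geq\alpha r\quad&&(1/4\leq s\leq2),
\end{aligned}
\end{equation}
with constants $C_0$ and $\alpha\leq1$. For $z\in Z$, put
\[
\omega_z(x)=\psi(z)+c_r(|x-z|),\qquad V_z=\{x\in B_2(z)\mid\psi(x)>\omega_z(x)\}.
\]
Then $\psi-\omega_z\leq C_0r^2$ on $B_2(z)$. If $C_0r^2<\delta$, then $V_z\Subset B_2(z)$ by \eqref{eq:family}.

We locate $V_z$ more precisely. Write $x=z+t\tau+y$ with $\tau=\tau(z)$ and $y\perp\tau$, and put $s=|x-z|$. If $x\in V_z$, then
\[
s-C_0r^2<\psi(x)-\psi(z)\leq|x-z+\tau|-1.
\]
Squaring gives $s-t\leq3C_0r^2$, so that $|y|^2=s^2-t^2\leq12C_0r^2$. Thus $V_z$ lies within distance $C_1r$ of $\Gamma_z$, where $C_1=\sqrt{12C_0}$. In the opposite direction, put $\beta=\alpha/16$. If $x\in Q(z,\beta r)$, then $s\leq t+2|y|^2$. By Lemma \ref{lem:seg}\,(a) and \eqref{eq:cr}, we get $\psi(x)-\omega_z(x)\geq\alpha r^2-3\beta^2r^2>0$. Hence $Q(z,\beta r)\subset V_z$.

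Let $M=4(C_1+2)$, and let $z_1,\dots,z_k\in Z$ be $Mr$-separated, where $k=k(Mr)$. We write $\omega_i=\omega_{z_i}$, $V_i=V_{z_i}$ and $Q_i=Q(z_i,\beta r)$. By \eqref{eq:sep}, $Q_i\cap V_j=\emptyset$ for $i\neq j$. Define weakly spacelike functions by $u_0=\psi$ and
\[
u_i=\min\{u_{i-1},\omega_i\}\ \text{ in }B_2(z_i),\qquad u_i=u_{i-1}\ \text{ elsewhere}.
\]
The function $\zeta_i=u_{i-1}-u_i\geq0$ vanishes outside $V_i$, and in particular at $z_i$. By \eqref{eq:cat}, we have $\int\nabla F(\nabla\omega_i)\cdot\nabla\zeta_i\,dx=0$. Therefore
\[
\int\bigl(F(\nabla u_{i-1})-F(\nabla u_i)\bigr)dx=\int_{\{\zeta_i>0\}}R(\nabla u_{i-1},\nabla\omega_i)\,dx,
\]
where $R(p,p')=F(p)-F(p')-\nabla F(p')\cdot(p-p')\geq0$. For $|p|\leq1$ and $|p'|<1$, we have $1-p\cdot p'\geq(1-|p'|^2)/2$, and so
\[
R(p,p')=\frac{1-p\cdot p'}{\sqrt{1-|p'|^2}}-\sqrt{1-|p|^2}\geq\frac12\sqrt{1-|p'|^2}-\sqrt{1-|p|^2}.
\]
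On $Q_i$ we have $u_{i-1}=\psi$ and $\zeta_i>0$. By \eqref{eq:cr} and Lemma \ref{lem:seg}\,(b),
\[
\int\bigl(F(\nabla u_{i-1})-F(\nabla u_i)\bigr)dx\geq\Bigl(\frac{\alpha r}{2}-4\beta r\Bigr)|Q_i|\geq cr^n.
\]
We sum over $i$, and apply \eqref{eq:var} with $\zeta=u_k-\psi$. Setting $V=\bigcup_iV_i$, we obtain
\[
ckr^n\leq\int(\psi-u_k)\,d\rho\leq C_0r^2\rho^+(V)\leq C_0r^2\|\rho\|_{L^q(V)}|V|^{1-1/q}.
\]
Since $|V|\leq Ckr^{n-1}$, this implies
\[
k(Mr)\,r^{n-1-q}\leq C\int_V|\rho|^q\,dx.
\]
The right-hand side is bounded, so $|V|=O(r^q)$. Hence the right-hand side tends to zero, and \eqref{eq:goal} follows.

The last assertion of the theorem holds because a segment has positive $\Hm^1$-measure.\qed

\subsection{Proof of Corollary \ref{cor:3}}

Let $\psi$ be a variational solution without complete lightlike lines. The set $L(\psi)$ is $\sigma$-compact, and it carries the measures $\pi_\pm$ of Theorem \ref{thm:1}. By Theorem \ref{thm:2}, either assumption implies $|\rho|(L(\psi))=0$. Hence $\pi_\pm=0$ in $B_0$, and \eqref{eq:reduced} is the equation \eqref{eq:BI}. This gives existence for (D) and (E). Uniqueness holds since weak solutions are variational solutions.

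In the problem (E), suppose only that $\rho^+(L(\psi))=0$, and take $B_0=B_R$. Then $\pi_+(B_R)=0$, so $\pi$-almost every segment has its terminal point outside $B_R$. A lightlike segment has length at most $2\|\psi\|_\infty$. Therefore $D^s=0$ in the ball of radius $R-2\|\psi\|_\infty$, and letting $R\to\infty$ we get $D^s=0$. The case of $\rho^-$ is symmetric.\qed

\subsection{Two point charges}

\begin{proof}[Proof of Theorem \ref{thm:4}]
A dilation by the factor $l$ multiplies the charges by $l^{n-1}$. We may thus assume that $p=e_1=(1,0,\dots,0)$ and $p'=-e_1$. We write $x=(x_1,y)$ with $y\in\R^{n-1}$. Let $\psi_a$ be the variational solution for $\rho_a=a(\delta_{e_1}-\delta_{-e_1})$. By uniqueness, $\psi_a$ is odd in $x_1$, so $\psi_a(e_1)\leq1$. Comparing the value of the functional with that of the zero function, we see that $\psi_a(e_1)\geq0$. Lemma \ref{lem:comp}, applied to $\psi_a$ and constants in $\R^n\setminus\{\pm e_1\}$, gives $|\psi_a|\leq1$.

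Suppose that $\psi=\psi_a$ satisfies $\psi(e_1)<1$. By Theorem \ref{thm:2} applied in $\R^n\setminus\{\pm e_1\}$, any lightlike segment there extends to a complete lightlike line of that domain. As $\psi$ is bounded, this line could only be the segment between $-e_1$ and $e_1$, which is not lightlike. Hence $\psi$ has no lightlike segments. By Theorem \ref{thm:1} and Fact \ref{fact:BS}, it has the properties stated in (a). We now show that in this case
\begin{equation}\label{eq:bound}
a\leq|B_5|+2\cdot5^{n-1}\int_{\{|y|<4\}}\frac{dy}{|y|}.
\end{equation}
The integral is finite because $n\geq3$.

Put $D=W\nabla\psi$, $A=B_4\setminus B_3$ and $\chi(x)=\min\{1,(4-|x|)_+\}$. We test the equation with $\chi\min\{1,(x_1)_+/\eps\}$ and let $\eps\to0$. Since $D$ is continuous near $\{x_1=0\}$, this gives
\begin{equation}\label{eq:flux}
a\leq\int_A|D|\,dx+\int_{\R^{n-1}}\chi(0,y)\,D(0,y)\cdot e_1\,dy.
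\end{equation}
To estimate the first term, let $d=\dist(\cdot,A)$ and $u=\max\{-d,\min\{\psi,d\}\}$. This function is weakly spacelike, vanishes on $A$, and equals $\psi$ outside $B_5\setminus B_2$. Hence
\[
\int_{B_5}D\cdot(\nabla\psi-\nabla u)\,dx=0.
\]
Since $D\cdot\nabla\psi\geq|D|-1$, the integrand is at least $-1$ everywhere, and at least $|D|-1$ on $A$. Thus $\int_A|D|\,dx\leq|B_5|$.

For the second term, fix $y$ with $0<|y|<4$. Put
\[
z=(-1,y),\qquad r=\frac{|y|}{2\cdot5^{n-1}},\qquad\omega(x)=c_r(|x-z|)-c_r(1).
\]
Then $\omega\geq0$ on $\{x_1\geq0\}$, and $\omega(0,y)=0$. The number $s=|e_1-z|=\sqrt{4+|y|^2}$ lies between $2$ and $5$, and
\[
(s-1)^2=1+\frac{s|y|^2}{s+2}\geq1+\frac{|y|^2}{2}\geq1+r^2s^{2n-2}.
\]
Hence $\omega(e_1)\geq(s-1)c_r'(s)\geq1\geq\psi(e_1)$. Applying Lemma \ref{lem:comp} to $\psi$ and $\omega+\eps$ in $\{x_1>0\}\setminus\{e_1\}$, we get $\psi\leq\omega$ in the half-space. At $(0,y)$ both functions vanish, and both gradients are parallel to $e_1$. By \eqref{eq:cat}, it follows that $D(0,y)\cdot e_1\leq1/r$. Together with \eqref{eq:flux}, this proves \eqref{eq:bound}.

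By \eqref{eq:bound}, the set $\mathcal A=\{a>0\mid\psi_a(e_1)=1\}$ is not empty. Let $a_0\in\mathcal A$ and $a>a_0$. If $\psi_{a_0}+\zeta$ is weakly spacelike, then $\zeta(e_1)\leq\zeta(-e_1)$, so that $\int\zeta\,d\rho_a\leq\int\zeta\,d\rho_{a_0}$. Hence $\psi_{a_0}$ satisfies \eqref{eq:var} for $\rho_a$, that is, $\psi_a=\psi_{a_0}$. Put $a_*=\inf\mathcal A$. Then all $\psi_a$ with $a>a_*$ are equal to one function $\psi_*$, and by passing to the limit in \eqref{eq:var}, so is $\psi_{a_*}$. Since $\psi_*(e_1)=1$, while the solution for $a=0$ vanishes, we have $a_*>0$.

It remains to compute the source of $\psi_*$. By \eqref{eq:reduced} for $\rho_{a_*}$ and by oddness, $\psi_*$ is a weak solution for $\rho_b$ with some $b\in[0,a_*]$. Then $\psi_*=\psi_b$, so that $b\in\mathcal A$ and $b=a_*$. This proves (a) and (b) with $\kappa_n=2^{1-n}a_*$. For $a>a_*$, a weak solution of (E) would be a variational solution and hence equal to $\psi_*$, whose source is $\rho_{a_*}\neq\rho_a$.
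\end{proof}

\begin{remark}
For $a>a_*$, the measure $W\nabla\psi_*\,dx+(a-a_*)\cur{p',p}$ is a dual field with source $\rho_a$. Thus the surrounding space carries the flux $a_*$, and the excess runs along the lightlike segment. For $n=2$ the integral in \eqref{eq:bound} diverges. This agrees with the infinite boundary values of the dual minimal graph along a lightlike segment in \cite{AF}.
\end{remark}

\subsection{Examples}\label{sec:ex}

We finally show that the dimensions in Theorem \ref{thm:2} and Corollary \ref{cor:3} are optimal. The construction is a fractal version of the examples in \cite{BIMM}, where the idea of adding charges along lightlike segments also appears.

\begin{proposition}
Let $n\geq3$, $1\leq q<n-1$ and $1<s<n-q$.
\begin{itemize}
\item[(a)] There is a compactly supported weak solution $\psi$ on $\R^n$, with a source $\rho_0\in L^q(\R^n)$, such that $\Hm^s(L(\psi))>0$.
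\item[(b)] There is a compactly supported finite measure $\rho$ such that $|\rho|$ vanishes on all $\Hm^s$-null Borel sets and {\rm (E)} has no weak solution.
\end{itemize}
\end{proposition}

\begin{proof}
We write $x=(t,y)\in\R\times\R^{n-1}$. Let $Z\subset\R^{n-1}$ be a self-similar Cantor set of dimension $s-1$. It carries a probability measure $\mu$ with $\mu(B_r(y))\leq Cr^{s-1}$, and its $r$-neighborhood has measure $O(r^{n-s})$. Let $d$ be the regularized distance to $Z$ \cite[Chapter VI, Theorem 2]{St}. It is smooth off $Z$ and comparable to $\dist(\cdot,Z)$, with $|\nabla d|\leq C$ and $|\nabla^2d|\leq C/d$.

Take a compactly supported function $g\colon\R^{n-1}\to[0,1]$ which equals $1-d^2$ near $Z$, and is smooth and less than $1$ off $Z$. Then $\nabla^2g$ is bounded and $|\nabla g|^2\leq C_2(1-g)$ for some $C_2$. Choose an integer $k\geq2$ with $q(1+2/k)<n-s$. Take $f\in C^2_c(\R)$ and an interval $J=[-\delta,\delta]$ such that $f'=1$ on $J$, $|f'|<1$ off $J$, and $1-f'$ is a constant multiple of $\dist(\cdot,J)^k$ near $J$. Then $|f''|\leq C(1-f'^2)^{1-1/k}$. After shrinking the graph of $f$ by a dilation, we may assume that $C_2f^2\leq1/2$.

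Put $\psi(t,y)=f(t)g(y)$. Then
\[
W^{-2}=1-f'^2g^2-f^2|\nabla g|^2\geq\tfrac12\max\{1-f'^2,\,1-g\}.
\]
Thus $\psi$ is weakly spacelike, and $L(\psi)$ contains $J\times Z$, which has positive $\Hm^s$-measure. Off $\R\times Z$, define
\[
\rho_0=-\dv(W\nabla\psi)=-W\Delta\psi-W^3\,\nabla^2\psi(\nabla\psi,\nabla\psi).
\]
Since $|\nabla^2\psi(\nabla\psi,\nabla\psi)|\leq C(|f''|+|\nabla g|^2)\leq CW^{-2+2/k}$, we have
\[
|\rho_0|\leq CW^{1+2/k}\leq Cd^{-1-2/k}\quad\text{on }\supp\psi.
\]
Hence $\rho_0\in L^q(\R^n)$ and $W\in L^1_{\rm loc}(\R^n)$. To verify the equation across $\R\times Z$, we multiply a test function by a cutoff in $y$ which vanishes where $\dist(y,Z)<r$ and equals $1$ where $\dist(y,Z)>2r$. Since $W|\nabla_y\psi|$ is bounded, the resulting error is $O(r^{n-s-1})$, which tends to zero. This proves (a).

For (b), let $\rho_1$ be the measure $t\,dt\,d\mu(y)$ on $J\times Z$. We have $|\rho_1|(B_r(x))\leq Cr^s$, so $|\rho_0+\rho_1|$ vanishes on $\Hm^s$-null sets. If $\psi+\zeta$ is weakly spacelike, then $\zeta(t,y)\leq\zeta(-t,y)$ for $0\leq t\leq\delta$ and $y\in Z$, and hence $\int\zeta\,d\rho_1\leq0$. Therefore $\psi$ is also the variational solution of (E) for $\rho=\rho_0+\rho_1$. A weak solution for $\rho$ would have to coincide with $\psi$, which is impossible since $\rho_1\neq0$.
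\end{proof}

%==========================================================
\end{document}
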